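\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf 1}
\newcommand{\ceff}{c_{\mathrm{eff}}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
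\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\title[The spectral gap of the interchange process on hypergraphs]
{Caputo's spectral gap conjecture holds asymptotically, and exactly in all but boundedly many representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Interchange process, block shuffle, weighted hypergraph, spectral gap, moving particle lemma, representations of the symmetric group.}
\subjclass[2020]{05C65, 20C30, 60J27, 60K35}

\begin{document}

\begin{abstract}
Caputo conjectured that the interchange process on any weighted hypergraph has the same spectral gap as a single particle.
We prove two results that hold with no restriction on the weights or on the sizes of the hyperedges.
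First, there is an absolute constant $K$ such that the conjectured inequality holds in every irreducible representation with at least $K$ boxes below the first row.
The spectral gap of the full process is therefore always that of at most $K$ labelled particles.
Second, on $n$ vertices the ratio of the two gaps is at least $1-O(\log\log n/\log n)$.
We also obtain the exact conjecture whenever no hyperedge carries almost all of the variance of a slow one-particle mode.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $V$ be a set of $n\ge3$ vertices. A \emph{weighted hypergraph} assigns a weight $\alpha_B\ge0$ to each $B\subseteq V$ with $|B|\ge2$. We call these sets \emph{blocks}. In any orthogonal representation of the symmetric group $\fS_V$, put
\begin{equation}\label{eq:generator}
 P_B:=\frac1{|B|!}\sum_{g\in\fS_B}g,\qquad Q_B:=I-P_B,\qquad
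 \cL:=\sum_B\alpha_BQ_B .
\end{equation}
Both $P_B$ and $Q_B$ are orthogonal projections. In the regular representation, $-\cL$ generates the \emph{interchange process} on the hypergraph, also called the block shuffle: each vertex holds a labelled particle, and at rate $\alpha_B$ the particles in $B$ are permuted uniformly.

A single particle performs the random walk with conductances $c_{uv}=\sum_{B\ni u,v}\alpha_B/|B|$. Its spectral gap $\gamma$ is the least eigenvalue of $\cL$ on the space $W\subset\RR^V$ of vectors with zero sum. For a partition $\lambda\vdash n$, let $\gamma_\lambda$ be the least eigenvalue of $\cL$ on the Specht module $S^\lambda$, and call $n-\lambda_1$ the \emph{level} of $\lambda$. As $W\cong S^{(n-1,1)}$, the spectral gap of the interchange process satisfies
\[
 \gap(\alpha):=\min_{\lambda\ne(n)}\gamma_\lambda\le\gamma .
\]

\begin{conjecture}[Caputo; see \cite{Cesi,BC,AKP}]\label{conj}
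Every weighted hypergraph satisfies $\gap(\alpha)=\gamma$.
\end{conjecture}

For blocks of size two this is Aldous' conjecture, which Caputo, Liggett, and Richthammer \cite{CLR} proved by removing one vertex at a time with the octopus inequality. For hypergraphs, Bristiel and Caputo \cite{BC} and Alon, Kozma, and Puder \cite{AKP} verified it in several structured families, including weights that depend only on $|B|$. Recent work studies its analogues for wreath products, unitary groups, and exchange models \cite{LP,AP,CQS}.

Our starting point is Chen's work on the moving particle lemma $\cL\ge\ceff(x,y)(I-\tau_{xy})$ for graphs \cite{Chen17,Chen26}, where $\tau_{xy}$ is a transposition and $\ceff$ is the effective conductance. That inequality is what remains of the vertex removal argument when only two vertices are left. In \cite{Chen26} its equality cases are located one representation at a time, using a pseudometric that each vector induces on $V$. We ask in the same way which representations can carry the spectral gap of a hypergraph.

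Two features of graphs are lost in this setting. The moving particle lemma is false (Remark~\ref{rem:MPL}), so vertices cannot be removed by electrical reduction. Also, $\gamma_\lambda$ need not grow with the level, as it does in comparison theorems for graphs such as those of \cite{AK,Alon}. For example, if the blocks of size $n-1$ have weight one and all others have weight zero, then $\gamma_\lambda/\gamma=1+1/(n-2)$ at every level from two on. An estimate that loses a constant factor therefore cannot prove the conjecture at any level.

\subsection{Summary of the main results}

Our first theorem proves the conjectured inequality outside a bounded number of representations.

\begin{theorem}[Bounded-level rigidity]\label{thm:level}
There is an absolute constant $K$ such that, for every $n$, every weighted hypergraph on $n$ vertices, and every $\lambda\vdash n$ with $\lambda_1\le n-K$,
\[
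 \gamma_\lambda\ge\gamma .
\]
The inequality is strict if the blocks $B\ne V$ of positive weight connect $V$. In particular, $\gap(\alpha)$ equals the spectral gap of the process that follows only $\min\{K,n\}$ labelled particles.
\end{theorem}

Thus the gap of a chain with $n!$ states is always that of a chain with at most $n^K$ states. A bounded list of representations that determines the gap was previously obtained for single conjugacy classes by Parzanchevski and Puder \cite{PP}.

To treat the remaining levels, let $\gamma_*$ be the least eigenvalue of $\sum_B\alpha_B(I-P_B\otimes P_B)$ on $W\otimes W$. This operator governs the second moments of the averaging process \cite{AL}, in which a vector $\psi$ is replaced by $P_B\psi$ at rate $\alpha_B$. Since $I-P_B\otimes P_B\ge Q_B\otimes I$, we have $\gamma_*\ge\gamma$.

\begin{theorem}[The sharp constant]\label{thm:sharp}
There is an absolute constant $C_0$ such that, with $\kappa_n:=C_0\log\log n/\log n$, every weighted hypergraph on $n$ vertices satisfies
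\[
 \min\{\gamma,\,(1-\kappa_n)\gamma_*\}\le\gap(\alpha)\le\gamma .
\]
In particular, $\gap(\alpha)\ge(1-\kappa_n)\gamma$.
\end{theorem}

The lower bound equals $\gamma$ under a condition that involves only one particle.

\begin{corollary}[Criterion for exact equality]\label{cor:exact}
Suppose $\gamma>0$, and let $W_0\subseteq W$ be spanned by the eigenvectors of $\cL$ with eigenvalue less than $2\gamma$. Assume that
\[
 \|P_B\psi\|^2\ge9\kappa_n\|\psi\|^2
 \qquad\text{whenever $\psi\in W_0$ and $\alpha_B>0$.}
\]
Then $\gamma_\lambda>\gamma$ for every $\lambda$ of level at least two, so Conjecture~\ref{conj} holds for $\alpha$.
\end{corollary}

We do not prove Conjecture~\ref{conj} in full. For large $n$, the case left open is that of levels $2,\dots,K-1$ on hypergraphs with $\gamma_*<\gamma/(1-\kappa_n)$. Our constants are large and have not been optimized.

Section~\ref{sec:prelim} sets up the particle representation and finds a margin of order $n^{-2}$ in the one-particle problem. Section~\ref{sec:entropy} uses this margin and an entropy estimate to treat the levels between $K$ and $n^{1-1/400}$. Section~\ref{sec:metric} treats all higher levels by means of the pseudometric of \cite{Chen26}. Section~\ref{sec:low} gives the asymptotic bound at bounded levels, and Section~\ref{sec:assembly} combines the three estimates.

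\section{Particle representation and a one-particle margin}
\label{sec:prelim}

Throughout, $C$ and $c$ denote positive absolute constants, and ``large $n$'' means $n$ above an absolute threshold. We fix
\[
 \ell:=\log n,\qquad a:=\tfrac1{400},\qquad \eps:=n^{-a}.
\]
We write $b=|B|$, let $e_u$ be the coordinate vectors of $\RR^V$, and let $\pi$ be the uniform probability vector. For a map $x$ from $V$ to a Euclidean space, put
\[
 \Var_B(x):=\frac1b\sum_{\{u,v\}\subseteq B}\|x_u-x_v\|^2 .
\]
For scalar $x$ this is $\|Q_Bx\|^2$. Arguing coordinatewise gives
\begin{equation}\label{eq:poincare}
 \Var_B(x)\le\Var_V(x),\qquad \sum_B\alpha_B\Var_B(x)\ge\gamma\Var_V(x).
\end{equation}

\subsection{Labelled particles}

Let $\cH_k$ be the space of functions on $V^k$ that vanish on noninjective tuples and sum to zero in each coordinate. We use the same letter for a tuple and for the set of its entries.

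\begin{lemma}[Realization of level $k$]\label{lem:young}
Let $\lambda$ have level $k\ge1$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $P_B=0$ on $S^\lambda$ whenever $b>n-k$.
\item $S^\lambda$ is isomorphic to a subrepresentation of $\cH_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Young's rule \cite[\S2.11]{Sagan}, $S^\lambda$ occurs in the permutation representation on injective $j$-tuples exactly when $j\ge k$. Frobenius reciprocity with $j=n-b$ gives (i). Summing over one coordinate is an equivariant map from functions of injective $k$-tuples to functions of injective $(k-1)$-tuples. It therefore annihilates each copy of $S^\lambda$, which gives (ii).
\end{proof}

A \emph{word} is a product $T=P_{B_1}\cdots P_{B_m}$. Take independent uniform $g_s\in\fS_{B_s}$, and put $\sigma_s=g_s\cdots g_1$ and $\sigma=\sigma_m$. Then $(TF)(z)=\EE F(\sigma z)$ for every function $F$ on $V^k$. The adjoint $T^*$ is the reversed word and corresponds to $\sigma^{-1}$.

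Maclaurin's inequality says that, for $\phi\ge0$ and a uniform $d$-subset $Y$ of $B$,
\begin{equation}\label{eq:maclaurin}
 \EE\prod_{v\in Y}\phi(v)\le\Bigl(\avg_{v\in B}\phi(v)\Bigr)^d .
\end{equation}
Applying it to $g_m,\dots,g_1$ in turn gives the block version of the classical correlation inequality for exclusion \cite[Chapter VIII]{Liggett}:
\begin{equation}\label{eq:negcor}
 \EE\prod_{u\in Z}\phi(\sigma u)\le\prod_{u\in Z}(T\phi)(u),
 \qquad Z\subseteq V,\quad\phi\ge0 .
\end{equation}
Finally, give each block a Poisson clock of rate $\alpha_B$, and let $T_t$ be the word of blocks that ring by time $t$, with later blocks on the right. Then $\EE T_t=e^{-t\cL}$ in every representation.

\subsection{The margin}

Removing the block $V$ lowers $\gamma$ and each $\gamma_\lambda$, $\lambda\ne(n)$, by exactly $\alpha_V$. If the remaining hypergraph is disconnected, its value of $\gamma$ is zero and Theorem~\ref{thm:level} is immediate. Otherwise we rescale the weights. It is therefore enough to prove the strict inequality in that theorem under the following assumption.

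\begin{assumption}[Normalization]\label{ass}
$\alpha_V=0$ and $\gamma=1$.
\end{assumption}

\begin{lemma}[Fourth-moment margin]\label{lem:margin}
Under Assumption~\ref{ass}, every unit vector $\psi\in W$ satisfies
\[
 \sum_B\alpha_B\bigl(1-\|P_B\psi\|^4\bigr)\ge1+\frac1{16n^2}.
\]
\end{lemma}

\begin{proof}
Put $q_B=\Var_B(\psi)$. The left-hand side is $1+R$, where
\[
 R=\Bigl(\sum_B\alpha_Bq_B-1\Bigr)+\sum_B\alpha_Bq_B(1-q_B),
\]
and both terms are nonnegative. We may assume $R\le1/16$. Let $\mathcal B$ consist of the blocks with $\alpha_B>0$ and $q_B>1/2$, and let $A$ be their total weight. Then
\[
 \sum_{B\notin\mathcal B}\alpha_Bq_B\le2R,\qquad
 \sum_{B\in\mathcal B}\alpha_B(1-q_B)\le2R,\qquad
 1-2R\le A\le1+3R .
\]
Take $x_u=|\psi(u)|$. Its mean satisfies $\bar x\ge1/n$, and $\Var_B(x)\le q_B$ for every $B$. For $B\in\mathcal B$, choose $z\notin B$. Then $x_z^2\le\|P_B\psi\|^2=1-q_B$, and hence
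\[
 \Var_V(x)-\Var_B(x)=\|P_Bx-\bar x\one\|^2\ge(x_z-\bar x)^2\ge\frac1{2n^2}-(1-q_B).
\]
Now \eqref{eq:poincare} gives $\Var_V(x)\le4R+A\Var_V(x)-A/(2n^2)$. As $\Var_V(x)\le1$, we obtain $7R\ge(1-2R)/(2n^2)\ge7/(16n^2)$.
\end{proof}

\section{Entropy and the intermediate levels}
\label{sec:entropy}

\begin{definition}[Mixing word]
A word $T$ is \emph{mixing} if its operator norm on $W$ is at most $n^{-2}$.
\end{definition}

We show that a product of two mixing words contracts level $k$ by a factor $n^{-ck}$, whatever the lengths of the words. We expose particle trajectories one after another, a device used by Morris \cite{Morris} and by Morris, Rogaway, and Stegers \cite{MRS}.

\subsection{Conditioning on a small set of trajectories}

\begin{lemma}[Conditional mixing]\label{lem:conditional}
Let $T$ be mixing and let $Y\subseteq V$. For $x\notin Y$, let $q^x$ be the conditional law of $\sigma x$ given $(\sigma_su)_{u\in Y,\,s\le m}$. Then for all $t\ge0$,
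\[
 \PP\Bigl(\sum_{x\notin Y}\|q^x-\pi\|_1^2>8(1+7|Y|\ell+t)\Bigr)\le e^{-ct/\ell^2}.
\]
\end{lemma}

\begin{proof}
Write $\KL$ for relative entropy and $\Ent(r)=\KL(r\,|\,\pi)\in[0,\ell]$. Let $\cF_s$ be generated by the trajectories of $Y$ up to step $s$, and put $Y_s=\sigma_sY$. Define the probability vectors
\[
 R_s(v):=\tfrac12\bigl(\pi+\text{law of }g_m\cdots g_{s+1}v\bigr),
 \qquad M_s^x:=\EE[R_s(\sigma_sx)\mid\cF_s].
\]
Their entries are at least $1/(2n)$, so $|\log(nR_s(v))|$ and $|\log(nM_s^x)|$ are at most $\ell$ entrywise. Set
\[
 \Psi_s:=\sum_{x\notin Y}\Ent(M_s^x),\qquad
 \Theta_s:=\Psi_s-7\sum_{v\in Y_s}\Ent(R_s(v)).
\]
We claim that $\exp(c\Theta_s/\ell^2)$ is a supermartingale.

Fix $s$ and condition on $\cF_{s-1}$. Write $B=B_s$, $d=|Y_{s-1}\cap B|$, and $R_v=R_s(v)$. Put
\[
 \bar R=\avg_{v\in B}R_v,\qquad \chi_v=\KL(R_v\,|\,\bar R),\qquad \bar\chi=\avg_{v\in B}\chi_v .
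\]
Then $R_{s-1}=\bar R$ on $B$ and $R_{s-1}=R_s$ off $B$. The set $Z=Y_s\cap B$ is a uniform $d$-subset of $B$.

Suppose first that $0<d<b$. Let $R'$ and $R''$ be the averages of $R_v$ over $B\setminus Z$ and over $Z$. The numbers $w_x=\PP(\sigma_{s-1}x\in B\mid\cF_{s-1})$, $x\notin Y$, sum to $b-d$. For suitable probability vectors $O^x$ we have
\[
 M_{s-1}^x=w_x\bar R+(1-w_x)O^x,\qquad M_s^x=w_xR'+(1-w_x)O^x .
\]
We use the identity
\begin{equation}\label{eq:bregman}
 \Ent(r')-\Ent(r)=\langle\log(nr),r'-r\rangle+\KL(r'\,|\,r)
\end{equation}
and the joint convexity of $\KL$. Since $(b-d)(R'-\bar R)=-\sum_{v\in Z}(R_v-\bar R)$, they give
\[
 \Psi_s-\Psi_{s-1}\le-\sum_{v\in Z}\langle\phi,R_v-\bar R\rangle+(b-d)\KL(R'\,|\,\bar R).
\]
Here $\phi=(b-d)^{-1}\sum_xw_x\log(nM_{s-1}^x)$ is $\cF_{s-1}$-measurable and $\|\phi\|_\infty\le\ell$.

If $d\ge b/2$, convexity bounds the last term by $b\bar\chi\le2d\bar\chi$. If $d<b/2$, use the elementary bounds
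\[
 \sum\frac{(r'-r)^2}{2\max(r,r')}\le\KL(r'\,|\,r)\le\sum\frac{(r'-r)^2}{r}
\]
together with $R''\le(b/d)\bar R$ to get
\[
 (b-d)\KL(R'\,|\,\bar R)\le\frac{d^2}{b-d}\sum\frac{(R''-\bar R)^2}{\bar R}
 \le\frac{2bd}{b-d}\KL(R''\,|\,\bar R)\le4\sum_{v\in Z}\chi_v .
\]
In both cases the term is at most $\sum_{v\in Z}(4\chi_v+2\bar\chi)$. Applying \eqref{eq:bregman} to $R_v$ and $\bar R$, we arrive at
\[
 \Theta_s-\Theta_{s-1}\le\sum_{v\in Z}\zeta_v,\qquad
 \zeta_v:=-\langle\phi+7\log(n\bar R),R_v-\bar R\rangle-3\chi_v+2\bar\chi .
\]
If $d\in\{0,b\}$, then $\Psi_s=\Psi_{s-1}$ and the same bound holds with $\phi=0$.

The average of $\zeta_v$ over $B$ is $-\bar\chi$. Pinsker's inequality and $\chi_v\le2\ell$ give $|\zeta_v|\le C\ell$ and $\avg_B\zeta_v^2\le C\ell^2\bar\chi$. Since $e^z\le1+z+z^2$ for $|z|\le1$, we have $\avg_B\exp(c\zeta_v/\ell^2)\le1$ for small $c$. The claim now follows from \eqref{eq:maclaurin}.

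As $T$ is mixing, $\Psi_0\le n\sum_x\|R_0(x)-\pi\|_2^2\le1$. Markov's inequality gives $\PP(\Psi_m>1+7|Y|\ell+t)\le e^{-ct/\ell^2}$. Finally, $M_m^x=(\pi+q^x)/2$, so $\|q^x-\pi\|_1^2\le8\Ent(M_m^x)$.
\end{proof}

\subsection{Contraction by two mixing words}

\begin{proposition}[Contraction at level $k$]\label{prop:contraction}
There is an absolute constant $c_0>0$ such that, for large $n$ and $1\le k\le\eps n$, any two mixing words $T,T'$ satisfy $\|TT'\|\le n^{-c_0k}$ on $\cH_k$.
\end{proposition}

\begin{proof}
In this proof, norms on $\cH_k$ refer to the uniform probability measure on injective $k$-tuples. Let $F,F'\in\cH_k$ be unit vectors, and put $G=T'F'\in\cH_k$. We must bound $\langle F,TG\rangle$. Set
\[
 J=\lceil k\eps^{-1/16}\rceil,\qquad \iota=\eps^{1/8},\qquad \beta=a/64 .
\]
Let $x$ be a uniform injective $J$-tuple, independent of the permutation $\sigma$ of $T$, and let $y=\sigma x$. Then
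\[
 \langle F,TG\rangle=\EE\,U(x,y),\qquad U(x,y):=\avg_SF(x_S)G(y_S),
\]
where $S$ ranges over ordered $k$-tuples of distinct indices in $\{1,\dots,J\}$.

\emph{Step 1: a pointwise bound.} Let $\sigma'$ be the permutation of $T'$. For $k$-sets $Z,Z'$, inequality \eqref{eq:negcor} gives $\PP(\sigma'Z=Z')\le(2k/n)^k\le(2e)^k\binom nk^{-1}$. By Jensen's inequality, the average of $G^2$ over the orderings of any $k$-set is at most $(2e)^k$. Hence $U(x,y)^2\le(2e)^k\avg_SF(x_S)^2$, and
\begin{equation}\label{eq:Ucrude}
 \EE\,U(x,y)^2\le(2e)^k .
\end{equation}

\emph{Step 2: independent tuples.} Suppose $|S\setminus S'|=r$. To compute $\EE[F(x_S)\mid x_{S'}]$, we sum $r$ coordinates of $F$ over the complement of the $r$-set $x_{S'\setminus S}$ and divide by $r!\binom{n-k}r$. Since $F\in\cH_k$, that sum equals $(-1)^r$ times the sum over the $r!$ orderings of $x_{S'\setminus S}$. Therefore $|\EE F(x_S)F(x_{S'})|\le\binom{n-k}r^{-1}$. If $\tilde y$ is an independent copy of $x$, then $\|G\|\le1$ yields
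\begin{equation}\label{eq:Uindep}
 \EE\,U(x,\tilde y)^2\le\binom Jk^{-1}\sum_{r=0}^k\binom kr\binom{J-k}r\binom{n-k}r^{-1}
 \le\Bigl(\frac{2k}J\Bigr)^k\le(2\eps^{1/16})^k .
\end{equation}

\emph{Step 3: exposing the trajectories.} Reveal $x_1$ and its trajectory, then $x_2$ and its trajectory, and so on. At stage $i$, let $q^{x_i}$ be as in Lemma~\ref{lem:conditional} with $Y=\{x_1,\dots,x_{i-1}\}$. Call $i$ \emph{bad} if $q^{x_i}(y_i)>(1+\iota)/n$. Since $J\ell=o(\iota^4n)$, the lemma shows that
\begin{equation}\label{eq:typical}
 \sum_{u\notin Y}\|q^u-\pi\|_1^2\le\iota^4n
\end{equation}
holds at all $J$ stages, except with probability at most $J\exp(-c\sqrt\eps\,n/\ell^2)\le n^{-k}$.

Any probability vector $q$ gives mass at most $\|q-\pi\|_1/\iota$ to $\{q>(1+\iota)/n\}$. Given the earlier stages, $x_i$ is uniform on at least $n/2$ vertices. So whenever \eqref{eq:typical} holds, $i$ is bad with conditional probability at most $2\iota$. Let $\mathcal A$ be the event that fewer than $\beta k$ indices are bad. The Chernoff bound gives, for large $n$,
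\begin{equation}\label{eq:badprob}
 \PP(\mathcal A^c)\le n^{-k}+\Bigl(\frac{2eJ\iota}{\beta k}\Bigr)^{\beta k}\le2\eps^{\beta k/20}.
\end{equation}

\emph{Step 4: change of measure.} Given $x$, the probability of a prescribed value of $y$ together with a prescribed set of $j$ bad indices is at most $((1+\iota)/n)^{J-j}$, by successive conditioning. We sum over the sets with $j<\beta k$ and use $\iota J\le k$. This shows that the law of $(x,y)$ restricted to $\mathcal A$ is at most $2e^kn^{2\beta k}=2e^k\eps^{-k/32}$ times the law of $(x,\tilde y)$. By Cauchy--Schwarz, \eqref{eq:Ucrude}, \eqref{eq:Uindep}, and \eqref{eq:badprob},
\[
 |\EE\,U(x,y)|\le\sqrt2\,(2e\eps^{1/32})^{k/2}+\sqrt2\,(2e\eps^{\beta/20})^{k/2}\le n^{-c_0k}. \qedhere
\]
\end{proof}

\subsection{Stopping at the second mixing word}

\begin{proposition}[Intermediate levels]\label{prop:middle}
Under Assumption~\ref{ass}, for large $n$, every $\lambda$ of level $k$ with $27/c_0\le k\le\eps n$ satisfies $\gamma_\lambda>1$.
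\end{proposition}

\begin{proof}
For $\psi\in W$, the vector $T_t^*\psi$ jumps to $P_BT_t^*\psi$ at rate $\alpha_B$. Lemma~\ref{lem:margin} gives
\[
 \EE\|T_t^*\psi\|^4\le e^{-t-t/(16n^2)}\|\psi\|^4 .
\]
Let $t_1$ be the first time at which $T_t$ is mixing. Bounding the operator norm on $W$ by the Hilbert--Schmidt norm, we get $\PP(t_1>t)\le n^{10}e^{-t-t/(16n^2)}$. Hence $\EE e^{t_1}\le1+16n^{12}\le n^{13}$.

Let $t_2$ be the first time at which the blocks ringing after $t_1$ form a mixing word. By the strong Markov property, $\EE e^{t_2}\le n^{26}$. Suppose $\cL F=\mu F$ with $0\ne F\in\cH_k$ and $\mu\le1$. Then $e^{\mu t}T_tF$ is a martingale, and up to time $t_2$ its norm is at most $e^{t_2}\|F\|$. Optional stopping and Proposition~\ref{prop:contraction} give
\[
 \|F\|=\bigl\|\EE\bigl[e^{\mu t_2}T_{t_2}F\bigr]\bigr\|\le n^{26-c_0k}\|F\|<\|F\|,
\]
a contradiction. The claim follows from Lemma~\ref{lem:young}.
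\end{proof}

\section{The transposition metric and the high levels}
\label{sec:metric}

In this section $n$ is large, $\lambda$ has level $k>\eps n$, and $F\in S^\lambda\subseteq\cH_k$ is a unit vector for the counting norm. Put $h(B):=\|Q_BF\|^2$. We construct a one-particle test function that does not depend on the weights.

\begin{proposition}[Simultaneous comparison of all blocks]\label{prop:embedding}
There are $\vartheta<1$ and a nonconstant map $x$ from $V$ to a Euclidean space such that
\[
 \Var_B(x)\le\vartheta\,h(B)\Var_V(x)\qquad\text{whenever }b\le n-k .
\]
\end{proposition}

\subsection{Diagrams with a short first row}

Following \cite[\S3]{Chen26}, define
\[
 \delta(u,v)^2:=\langle F,(I-\tau_{uv})F\rangle=\tfrac12\|F-\tau_{uv}F\|^2\le2 .
\]
This is a pseudometric. To see it, decompose $F$ under the symmetric group on three given vertices. On a trivial or sign component the three distances are equal, and on a two-dimensional component they are the distances between three real numbers. Minkowski's inequality combines the components. Since $\tau_{uv}$ fixes $P_BF$ for $u,v\in B$, we also have
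\begin{equation}\label{eq:deltaB}
 \delta(u,v)^2\le2h(B),\qquad u,v\in B .
\end{equation}

\begin{lemma}[Localized unit vectors]\label{lem:omega}
For every $0<\eta\le1$ there are unit vectors $\omega_u\in\RR^V$, $u\in V$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Var_B(\omega)\le C\ell^2\eta^{-1}b\,h(B)$ for every $B$.
\item $\langle\omega_u,\omega_v\rangle\le1/n$ whenever $\delta(u,v)^2\ge\eta/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda=4\ell/\sqrt\eta$, and let $\omega_u$ be the normalization of $w\mapsto e^{-\Lambda\delta(u,w)}$. The entries of $\omega_u$ and $\omega_v$ agree up to a factor $e^{\pm2\Lambda\delta(u,v)}$. Together with $\|\omega_u-\omega_v\|\le2$, this gives $\|\omega_u-\omega_v\|\le4\Lambda\delta(u,v)$. Now (i) follows from \eqref{eq:deltaB}. The normalizing constants are at least one, so $\langle\omega_u,\omega_v\rangle\le ne^{-\Lambda\delta(u,v)}$, which gives (ii).
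\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:embedding} when $\lambda_1\le\eps n$]
The sum of all transpositions acts on $S^\lambda$ as the sum of the contents of $\lambda$, which is at most $n(\lambda_1-1)/2$. Thus the average of $\delta^2$ over $V^2$ is at least $k/n\ge1/2$. As $\delta^2\le2$, at least one eighth of the pairs have $\delta^2\ge1/4$. Take $x=\omega$ with $\eta=1$. Then $\Var_V(x)\ge n/16$, while $\Var_B(x)\le C\ell^2\eps n\,h(B)$ for $b\le\lambda_1$.
\end{proof}

\subsection{The hopping energy}

For the rest of the section, assume that both $k$ and $n-k$ exceed $\eps n$. We keep only the part of $\delta^2$ in which a particle moves to an empty vertex. On functions of injective $k$-tuples, let $H_{uv}$ be $I-\tau_{uv}$ times the indicator that exactly one of $u,v$ is occupied. Let $F_i(u,y)$ be the value of $F$ with $u$ in coordinate $i$ and $y\in V^{k-1}$ in the others. Define
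\begin{equation}\label{eq:D}
 D(u,v):=\langle F,H_{uv}F\rangle
 =\sum_{i=1}^k\sum_{y\not\ni u,v}\bigl[F_i(u,y)-F_i(v,y)\bigr]^2\le\delta(u,v)^2,
\end{equation}
with $D(u,u)=0$. Put $G:=-\frac12Q_VDQ_V$, an $n\times n$ matrix with entries in $[-2,2]$. We write $G[\psi]=\langle\psi,G\psi\rangle$, and likewise for other matrices. Then $G[e_u-e_v]=D(u,v)$, and we set
\[
 \cE_B:=\tr(Q_BG)=\frac1b\sum_{\{u,v\}\subseteq B}D(u,v).
\]

\begin{lemma}[Properties of the hopping energy]\label{lem:hopping}
The following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cE_V=k(n-k+1)/n\ge\eps n/2$. If $b\le n-k$, then $\cE_B\le m_Bh(B)$, where
\[
 m_B:=\min\{b,\ \cE_V-\eps^3n/2\}.
\]
\item $G\ge-4I$, and $G[e_u-\psi]\ge-4\|\psi\|^2$ whenever the entries of $\psi$ sum to one.
\item $\Var_B(D(\cdot,w))\le C\bigl(h(B)+b\,h(B)^2\bigr)$ for all $B$ and $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
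Item (i): By \eqref{eq:D},
\[
 \cE_B=\sum_{i=1}^k\sum_y\frac{|B\setminus y|}{b}\Var_{B\setminus y}\bigl(F_i(\cdot,y)\bigr).
\]
For $B=V$, the zero-sum condition gives the stated value. In general we may replace $F$ by $Q_BF$ in this formula and bound each variance by the sum of squares. A tuple with $j$ entries in $B$ then receives weight $j(b-j+1)/b$. This is at most $b$, and also at most $1+f(j,b-j)$, where $f(s,t)=st/(s+t)$. The function $f$ is concave, and both of its partial derivatives at $(k,n-k)$ are at least $\eps^2$. Since $j\le k$, $b-j\le n-k$, and $n-b\ge\eps n$,
\[
 f(j,b-j)\le f(k,n-k)-\eps^2(n-b)\le\cE_V-\eps^3n .
\]

Item (ii): Fix $u$ and put $\Gamma(v,w)=\frac12[D(u,v)+D(u,w)-D(v,w)]$. Then $\Gamma[\psi]$ equals $G[\psi]$ if $\psi$ sums to zero, and $G[e_u-\psi]$ if $\psi$ sums to one. It suffices to show $\Gamma\ge-4I$.

For $v\ne u$, let $d_v=H_{uv}F$. Let $a_v$ have coordinates $F_{ii'}(u,v,y)-F_{ii'}(v,u,y)$, indexed by ordered pairs $i\ne i'$ and by $y\in V^{k-2}$, where $F_{ii'}$ places its first two arguments in coordinates $i$ and $i'$. We claim that for distinct $v,w\ne u$,
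\begin{equation}\label{eq:gromov}
 \Gamma(v,w)=\langle d_v,d_w\rangle+\tfrac12\langle a_v,a_w\rangle .
\end{equation}
Both sides split according to the labels and positions of the particles outside $\{u,v,w\}$, so we fix these. If zero or three particles remain, both sides vanish. If one remains, both equal $(F(u)-F(v))(F(u)-F(w))$. If two remain, the parts of $F$ that are symmetric and antisymmetric in their labels contribute separately. Write $X=F(v,w)$, $Y=F(u,v)$, and $Z=F(u,w)$. In these two cases \eqref{eq:gromov} reads, respectively,
\begin{align*}
 (Z-X)^2+(Y-X)^2-(Y-Z)^2&=2(X-Z)(X-Y),\\
 (Z-X)^2+(Y+X)^2-(Y-Z)^2&=2(X-Z)(X+Y)+4YZ,
\end{align*}
and both are identities. Thus, with $d_u=a_u=0$, the matrix $\Gamma$ agrees off the diagonal with a Gram matrix. The diagonal of that Gram matrix is at most $\|d_v\|^2+\|a_v\|^2=\|F-\tau_{uv}F\|^2\le4$, while the diagonal of $\Gamma$ is nonnegative.

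Item (iii): If $w\in B$, use \eqref{eq:deltaB}. Otherwise let $\phi$ be a unit vector on $B$ with zero sum, and put $H=\sum_{u\in B}\phi(u)H_{uw}$. By symmetry, $P_BHP_B=0$. The vectors $H_{uw}P_BF$, $u\in B$, have a common norm, at most $2$, and a common pairwise inner product. Hence $\|HP_BF\|^2\le8$. As $\|H\|\le2\sqrt b$, writing $F=P_BF+Q_BF$ gives
\[
 \Bigl|\sum_{u\in B}\phi(u)D(u,w)\Bigr|=|\langle F,HF\rangle|\le2\sqrt{8h(B)}+2\sqrt b\,h(B).
\]
Take the supremum over $\phi$.
\end{proof}

\subsection{Construction of the test function}

If $G$ were a Gram matrix, Lemma~\ref{lem:hopping}(i) would prove Proposition~\ref{prop:embedding}. In general we keep its large eigenvalues and replace the rest using Lemma~\ref{lem:omega}.

\begin{proof}[Proof of Proposition~\ref{prop:embedding} when $\lambda_1>\eps n$]
Set $\eta=\eps^7$ and $\theta=\eps^{25}$, so that $\theta^{-2}=n^{1/8}$. Let $\Pi$ be the spectral projection of $G$ on the eigenvalues above $\theta n$. Put
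\[
 G'=G\Pi,\qquad G''=G-G',\qquad \xi_u=(G')^{1/2}e_u,\qquad r_u=G''_{uu}\le2 .
\]
Note that $-4I\le G''\le\theta nI$.

\emph{Step 1: the large eigenvalues.} We have $\Pi\one=0$ and $\|\Pi e_u\|^2\le\|Ge_u\|^2/(\theta n)^2\le4/(\theta^2n)$. If $\psi$ sums to one, so does $\psi'=\Pi e_u+(I-\Pi)\psi$. Lemma~\ref{lem:hopping}(ii) gives
\[
 G''[e_u-\psi]=G[e_u-\psi']\ge-\frac{16}{\theta^2n}-4\|\psi\|^2 .
\]
Take $\psi=\pi$, or take $\psi=\one_B/b$ and sum over $u\in B$. This yields
\begin{equation}\label{eq:remainder}
 r_u\ge-20n^{-7/8},\qquad \tr(Q_BG'')\ge-20n^{1/8}.
\end{equation}
In particular $\|\xi_u\|^2\le3$ and $\Var_B(\xi)=\tr(Q_BG')\le\cE_B+20n^{1/8}$. On the other hand, $G'\le G^2/(\theta n)$, so Lemma~\ref{lem:hopping}(iii) gives
\[
 \Var_B(\xi)\le\frac{\|Q_BD\|_{\HS}^2}{4\theta n}\le\frac C\theta\bigl(h(B)+n\,h(B)^2\bigr).
\]
We use the first bound when $h(B)\ge n^{-1/2}$ and the second otherwise. For $b\le n-k$ we obtain
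\begin{equation}\label{eq:xi}
 \Var_B(\xi)\le(m_B+n^{2/3})\,h(B).
\end{equation}

\emph{Step 2: small balls.} Put $b_*=160\theta n/\eta^2=160\eps^{11}n$. We claim that
\begin{equation}\label{eq:ball}
 r_u>\eta\quad\Longrightarrow\quad\#\{v:\delta(u,v)^2<\eta/4\}\le b_* .
\end{equation}
For each such $v$ we have $r_u+r_v-2G''_{uv}\le D(u,v)<\eta/4$, so $G''_{uv}\ge\eta/4$ by \eqref{eq:remainder}. But $(G'')^2\le\theta n(G''+8I)$, and therefore $\sum_v(G''_{uv})^2\le10\theta n$. This proves \eqref{eq:ball}.

\emph{Step 3: the total variance.} With $\omega$ from Lemma~\ref{lem:omega}, define
\[
 s_u:=\sqrt{\max\{r_u,\eta\}}-\sqrt\eta,\qquad x_u:=(\xi_u,\ s_u\omega_u).
\]
Then $r_u-3\sqrt\eta\le s_u^2\le\max\{r_u,0\}\le2$. By \eqref{eq:ball} and Lemma~\ref{lem:omega}(ii), $\|\sum_us_u\omega_u\|^2\le2n(b_*+1)$. Consequently,
\begin{equation}\label{eq:total}
 \Var_V(x)\ge\cE_V-3\sqrt\eta\,n-2(b_*+1)\ge\cE_V-\eps^3n/4 .
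\end{equation}

\emph{Step 4: the block variances.} In view of \eqref{eq:total}, it remains to prove that
\begin{equation}\label{eq:goal}
 \Var_B(x)\le(\cE_V-\eps^3n/3)\,h(B),\qquad b\le n-k .
\end{equation}

Suppose $b\le b_*$. Up to an additive constant, $G_{uu}$ is the average of $D(u,w)$ over $w$. Since $r_u=G_{uu}-\|\xi_u\|^2$, Lemma~\ref{lem:hopping}(iii) and \eqref{eq:xi} give $\Var_B(r)\le Cb_*h(B)$. Hence $\Var_B(s)\le Cb_*h(B)/\eta$. Using $\Var_B(s\omega)\le2\Var_B(s)+4\Var_B(\omega)$, we get
\[
 \Var_B(x)\le C\ell^2\eta^{-1}b_*h(B)\le C\ell^2\eps^4n\,h(B).
\]
This implies \eqref{eq:goal} because $\cE_V\ge\eps n/2$.

Suppose $b>b_*$ and $h(B)<\eta/8$. By \eqref{eq:deltaB} and \eqref{eq:ball}, $s$ vanishes on $B$. So \eqref{eq:goal} follows from \eqref{eq:xi}.

Finally, suppose $h(B)\ge\eta/8$. Then \eqref{eq:remainder} gives
\begin{align*}
 \Var_B(x)&\le\tr(Q_BG')+\sum_{u\in B}r_u+20n^{1/8}
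 =\cE_B+\frac{G''[\one_B]}b+20n^{1/8}\\
 &\le\cE_B+2\theta n\le(m_B+16\eps^{18}n)\,h(B),
\end{align*}
and \eqref{eq:goal} follows again.
\end{proof}

\begin{corollary}[High levels]\label{cor:high}
Under Assumption~\ref{ass}, for large $n$, every $\lambda$ of level $k>\eps n$ satisfies $\gamma_\lambda>1$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:embedding} to an eigenvector $F$ for $\gamma_\lambda$, and scale $x$ so that $\Var_V(x)=1$. If $b>n-k$, then $h(B)=1\ge\Var_B(x)$ by Lemma~\ref{lem:young}(i). Thus
\[
 \gamma_\lambda=\sum_B\alpha_Bh(B)\ge\sum_B\alpha_B\Var_B(x)\ge1 .
\]
Suppose $\gamma_\lambda=1$. As $\vartheta<1$, every block of positive weight has $\Var_B(x)\in\{0,1\}$. Center and normalize a nonconstant coordinate of $x$ to obtain a unit vector $\psi\in W$. On these blocks $\Var_B(\psi)=\Var_B(x)$. Hence $\sum_B\alpha_B(1-\|P_B\psi\|^4)=1$, contrary to Lemma~\ref{lem:margin}.
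\end{proof}

\section{Decoupling at bounded levels}
\label{sec:low}

Let $k\ge2$. We use the counting norm on functions on $V^k$. For a set $A$ of coordinates, let $P_B^A$ average over $g\in\fS_B$ acting simultaneously on the coordinates in $A$ and on no others. Define $T^A$ for a word $T$ in the same way, and put
\[
 \widetilde T:=T^{\{1\}}T^{\{2\}}T^{\{3,\dots,k\}} .
\]
Under $\widetilde T$, the first two particles use the same blocks as the others but ignore the exclusion rule. For $u\ne v$, put $\rho_F(u,v):=\sum_{z\ni u,v}F(z)^2$.

\begin{lemma}[Decoupling]\label{lem:decouple}
Suppose $F$ vanishes on noninjective tuples, and $\rho_F(u,v)\le w(u)+w(v)$ for all $u\ne v$, where $w\ge0$. Then every word $T$ satisfies $\|TF-\widetilde TF\|\le3\|w\|_1^{1/2}$.
\end{lemma}

\begin{proof}
Number the blocks so that $T=P_{B_m}\cdots P_{B_1}$. Put
\[
 F_s=P_{B_s}\cdots P_{B_1}F,\qquad w_s=P_{B_s}\cdots P_{B_1}w,\qquad
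 A_s=P_{B_m}\cdots P_{B_{s+1}},
\]
where $A_s$ is regarded as a matrix on $\RR^V$ acting on the first coordinate. By Jensen's inequality and induction, $\rho_{F_s}(u,v)\le w_s(u)+w_s(v)$.

Fix $s$ and write $B=B_s$, $P'=P_B^{\{1\}}$, and $P''=P_B^{\{2,\dots,k\}}$. A change of variables in $\fS_B$ gives $P'P_B=P''P_B=P'P''$. Hence
\[
 F_s=P'P''F_{s-1}+(I-P')F_s,\qquad P''(I-P')F_s=0 .
\]
Define $E_0=0$ and $E_s=P'P''E_{s-1}+(I-P')F_s$, so that $E_m=TF-T^{\{1\}}T^{\{2,\dots,k\}}F$. After $A_s$ is applied, the two terms of $E_s$ still lie in the range and the kernel of $P''$. Therefore
\begin{equation}\label{eq:pythagoras}
 \|A_sE_s\|^2\le\|A_{s-1}E_{s-1}\|^2+\|A_s(I-P')F_s\|^2 .
\end{equation}

For an injective $y\in V^{k-1}$, the function $F_s(\cdot,y)$ vanishes on $y$ and equals a constant $f(y)$ on $B\setminus y$. We put $f(y)=0$ if $B\subseteq y$. The function $f$ is $\fS_B$-invariant, and $Q_BF_s(\cdot,y)=-f(y)Q_B\one_{y\cap B}$. The indicator of a uniform $j$-subset of $B$ has covariance matrix $\frac{j(b-j)}{b(b-1)}Q_B$. Averaging over orbits, with $j=|y\cap B|$, gives
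\[
 \|A_s(I-P')F_s\|^2=\|A_sQ_B\|_{\HS}^2\sum_yf(y)^2\frac{j(b-j)}{b(b-1)}
 \le2\bar w_s\|A_sQ_B\|_{\HS}^2,
\]
where $\bar w_s$ is the value of $w_s$ on $B$. Indeed, the sum over $y$ is the average over distinct $u,v\in B$ of $\sum_{y\ni v}F_s(u,y)^2\le\rho_{F_s}(u,v)$.

These bounds telescope, because $A_{s-1}=A_sP_B$ implies
\[
 \bar w_s\|A_sQ_B\|_{\HS}^2=\sum_uw_s(u)\|A_se_u\|^2-\sum_uw_{s-1}(u)\|A_{s-1}e_u\|^2 .
\]
As $A_m=I$, summing \eqref{eq:pythagoras} gives $\|E_m\|^2\le2\|w\|_1$. If $k\ge3$, repeat the argument on coordinates $2,\dots,k$, regarding $F$ as vector-valued through its first coordinate. This separates the second particle at the same cost, and the lemma follows from the triangle inequality.
\end{proof}

\begin{lemma}[Escape from a sparse set of pairs]\label{lem:escape}
Let $\Lambda\ge1$, and let $\Omega$ be a symmetric set of ordered pairs of distinct vertices in which each vertex has at most $\Lambda$ partners. Let $S_t$ denote $e^{-t\cL}$ on functions of injective pairs. Then
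\[
 \|\one_\Omega S_t\|^2\le16\Lambda^{3/2}\bigl(e^{-2\gamma_*t}+n^{-1}\bigr).
\]
\end{lemma}

\begin{proof}
The left-hand side is $\|\one_\Omega S_{2t}\one_\Omega\|$. It therefore suffices to bound $\langle\phi,S_{2t}\phi\rangle$ for unit $\phi\ge0$ supported on $\Omega$. For a fixed word $T$, apply \eqref{eq:negcor} to $T^*$ to get
\[
 \PP(\sigma u=u',\,\sigma v=v')\le p(u')p(v'),\qquad p=T^*(e_u+e_v).
\]
Put $\hat\phi=\sum_{u,v}\phi(u,v)(e_u+e_v)^{\otimes2}$. Then $\|\hat\phi\|\le4\sqrt\Lambda$ and
\[
 \langle\phi,S_{2t}\phi\rangle\le\bigl\langle\hat\phi,\ \EE[T_{2t}\otimes T_{2t}]\,\phi\bigr\rangle .
\]
The operator on the right is a self-adjoint contraction that preserves $W\otimes W$ and has norm $e^{-2\gamma_*t}$ there. If a matrix $X$ has at most $2\Lambda$ nonzero entries in each row and column, its component orthogonal to $W\otimes W$ has squared norm at most
\[
 \|P_VX\|_{\HS}^2+\|XP_V\|_{\HS}^2\le4\Lambda\|X\|_{\HS}^2/n .
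\]
This applies to both $\phi$ and $\hat\phi$. So $\langle\phi,S_{2t}\phi\rangle\le4\sqrt\Lambda\,(e^{-2\gamma_*t}+4\Lambda/n)$.
\end{proof}

\begin{proposition}[Low levels]\label{prop:low}
For every weighted hypergraph and every $\lambda$ of level $k\ge2$,
\[
 \gamma_\lambda\ge\Bigl(1-\frac{C\log(k\log n)}{\log n}\Bigr)\gamma_* .
\]
\end{proposition}

\begin{proof}
We may scale so that $\gamma_*=1$, and assume $\mu:=\gamma_\lambda=1-\Delta$ with $\Delta>0$. Let $F\in\cH_k$ be a unit eigenvector for $\mu$. Put
\[
 \Lambda=n^{2\Delta/5},\qquad w(u)=\frac1\Lambda\sum_{v\ne u}\rho_F(u,v),\qquad
 \Omega=\{(u,v):\rho_F(u,v)>w(u)+w(v)\}.
\]
Then $\|w\|_1\le k^2/\Lambda$, and each vertex has at most $\Lambda$ partners in $\Omega$. Write $F=F'+F''$, where $F'$ is the restriction of $F$ to the tuples that contain a pair from $\Omega$.

The function $f=\sqrt{\rho_F}$ has norm at most $k$. Since $F=e^{\mu t}\,\EE T_tF$, Minkowski's inequality gives $f\le e^{\mu t}S_tf$ pointwise. Lemma~\ref{lem:escape} with $t=\ell/2$ now yields
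\[
 \|F'\|\le\|\one_\Omega f\|\le Ck\Lambda^{3/4}n^{-\Delta/2}.
\]

Next, $\EE\widetilde T_t=e^{-t\widetilde\cL}$, where
\[
 \widetilde\cL=\sum_B\alpha_B\bigl(I-P_B^{\{1\}}P_B^{\{2\}}P_B^{\{3,\dots,k\}}\bigr)
 \ge\sum_B\alpha_B\bigl(I-P_B^{\{1\}}P_B^{\{2\}}\bigr).
\]
As $F$ sums to zero in each of its first two coordinates, $\|\EE\widetilde T_1F\|\le e^{-1}$. Lemma~\ref{lem:decouple} applies to $F''$, so
\[
 e^{-1+\Delta}=\|\EE T_1F\|\le e^{-1}+3k\Lambda^{-1/2}+2\|F'\|\le e^{-1}+Ckn^{-\Delta/5}.
\]
Hence $\Delta\le Ckn^{-\Delta/5}$. Either $\Delta\le1/\ell$ or $n^{\Delta/5}\le Ck\ell$, and both alternatives give the claim.
\end{proof}

\section{The spectral gap of the interchange process}
\label{sec:assembly}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
Choose an integer $K\ge27/c_0$ that exceeds all the thresholds for $n$ used above. A partition of level at least $K$ exists only if $n>K$. Under Assumption~\ref{ass}, Proposition~\ref{prop:middle} and Corollary~\ref{cor:high} give $\gamma_\lambda>1$ for every such partition. The reduction preceding that assumption gives the general statement. Finally, by Young's rule, the process of $\min\{K,n\}$ labelled particles contains exactly the Specht modules of level at most $K$, and it contains the trivial one once.
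\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
At level one $\gamma_\lambda=\gamma$, and at levels at least $K$ we have $\gamma_\lambda\ge\gamma$. At levels $2,\dots,K-1$, Proposition~\ref{prop:low} gives $\gamma_\lambda\ge(1-\kappa_n)\gamma_*$ once $C_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
Put $\vartheta=9\kappa_n$, which the hypothesis forces to be at most one, and $s=\gamma_*-\gamma$. Let $X\in W\otimes W$ be a unit eigenvector for $\gamma_*$. Because
\[
 I-P_B\otimes P_B=Q_B\otimes I+P_B\otimes Q_B=I\otimes Q_B+Q_B\otimes P_B,
\]
each of the nonnegative quantities
\[
 \langle X,((\cL-\gamma)\otimes I)X\rangle,\qquad
 \langle X,(I\otimes(\cL-\gamma))X\rangle,\qquad
 \sum_B\alpha_B\|(P_B\otimes Q_B)X\|^2
\]
is at most $s$. Write $X=X_0+X_1$, where $X_0$ is the projection on $W_0\otimes W$. The first bound gives $\gamma\|X_1\|^2\le s$, and the second then gives $\langle X_1,(I\otimes\cL)X_1\rangle\le2s$. By the hypothesis, the third bound, and the triangle inequality,
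\[
 \vartheta\gamma\|X_0\|^2\le\vartheta\langle X_0,(I\otimes\cL)X_0\rangle
 \le\sum_B\alpha_B\|(P_B\otimes Q_B)X_0\|^2\le(\sqrt s+\sqrt{2s})^2\le6s .
\]
Thus $\vartheta\gamma\le7s$, and $(1-\kappa_n)\gamma_*\ge(1-\vartheta/9)(1+\vartheta/7)\gamma>\gamma$. This settles the levels $2,\dots,K-1$. The hypothesis also forces $\alpha_V=0$, so Theorem~\ref{thm:level} gives strict inequality at the higher levels.
\end{proof}

\subsection{Examples}

\begin{remark}[Transitive hypergraphs]
Suppose the weights are invariant under a transitive group and $\gamma>0$, and let $d=\dim W_0$. The projection on $W_0$ has constant diagonal $d/n$, so every unit $\psi\in W_0$ satisfies $\|Q_B\psi\|^2\le bd/n$. For large $n$, Corollary~\ref{cor:exact} therefore proves Conjecture~\ref{conj} for any mixture of blocks of size at most $n/(2d)$.
\end{remark}

\begin{remark}[Failure of the moving particle lemma]\label{rem:MPL}
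Let $V=A\sqcup A'$ with $|A|=|A'|=m\ge2$. Give $V$ weight one, and give $A$ and $A'$ weight $t$. For $x\in A$ and $y\in A'$, the one-particle effective conductance $\ceff(x,y)$ tends to $m/2$ as $t\to\infty$. Let $F\in S^{(m,m)}$ be a unit vector fixed by $\fS_A\times\fS_{A'}$, so that $\langle F,\cL F\rangle=1$. The sum of $I-\tau_{uv}$ over all pairs acts on $S^{(m,m)}$ as $m(m+1)$, and on $F$ only the $m^2$ pairs joining $A$ to $A'$ contribute. Hence
\[
 \ceff(x,y)\langle F,(I-\tau_{xy})F\rangle\longrightarrow\frac{m+1}2 .
\]
So the moving particle lemma does not extend to hypergraphs, even up to a constant factor.
\end{remark}

\end{document}
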